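\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}
\usepackage{enumitem}
\usepackage[colorlinks, linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
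\newcommand{\bbQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\NC}{\mathrm{NC}}

\begin{document}

\title[Absolute continuity of annealed equilibrium states]{Absolute continuity of annealed equilibrium states and of non-linear self-conformal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary: 37D35, 28A80; Secondary: 37C45, 37H12, 37E10}

\keywords{Annealed equilibrium states, random expanding maps, iterated function systems with overlaps, absolute continuity, Bernoulli convolutions, restricted projections}

\begin{abstract}
We determine which annealed equilibrium states of random expanding circle maps are absolutely continuous. For an open and dense set of smooth generators, and for all H\"older potentials at once, the marginal on the circle has dimension $\min\{1,h/\chi\}$, where $h$ is the entropy and $\chi$ the Lyapunov exponent, and it is absolutely continuous if and only if $h>\chi$. This follows from a criterion for arbitrary smooth iterated function systems on the line which requires no exclusion of parameters and no arithmetic hypothesis. In particular, for an open and dense set of such systems, all Gibbs measures with $h>\chi$ project to absolutely continuous measures. As an explicit case, the stationary measure of $x\mapsto\lambda x+\eps x^2\pm1$ is absolutely continuous for every $\lambda\in(1/2,1)$ and every sufficiently small $\eps>0$.
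\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statement of results}

When finitely many expanding maps are applied in random order, thermodynamic formalism produces two kinds of measures. The quenched measures $\mu_\omega$ belong to individual sequences $\omega$ of maps, while the annealed measure $\pi$ governs the averaged transfer operators. The annealed theory goes back to Baladi \cite{Bal} for independent choices. Stadlbauer, Varandas and Zhang \cite{SVZ} extended it to dependent choices and showed that $\pi$ is an average of the $\mu_\omega$. On the circle, the geometry of the quenched measures is well understood (see \cite{MSU}), and in general they are singular. This paper asks what the averaging does to them: what is the dimension of $\pi$, and when does $\pi$ have a density?

\smallskip
The inverse branches of $k$ expanding maps cover the circle $k$ times. Thus $\pi$ is a measure generated by an iterated function system with overlaps, and the question is a non-linear form of the problem of Erd\H{o}s on Bernoulli convolutions. One expects absolute continuity when the entropy $h$ exceeds the Lyapunov exponent $\chi$, but this can fail: the stationary measure of $x\mapsto\lambda x\pm1$ is singular if $1/\lambda\in(1,2)$ is a Pisot number \cite{Erd}. The known results which reach the threshold $h>\chi$ discard an unspecified null set of parameters; see \cite{Sol,Shm,SSS} for affine systems and \cite{SSU,BSSS} for non-linear families with a transversality condition. Results for individual systems rely on arithmetic properties, or on entropy much larger than the contraction \cite{Gar,Bou,Var,KK}; see also \cite{BZ} for nearly conservative random diffeomorphisms.

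More is known about the dimension. Hochman \cite{Hoc} computed it for exponentially separated self-similar measures, and a formula without separation is announced in \cite{OAI}. Rapaport \cite{Rap} extended Hochman's theorem to analytic systems with Bernoulli weights, and B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} verified his hypothesis on an open and dense set of analytic systems. These theorems do not decide absolute continuity.

\smallskip
We show that non-linearity gives absolute continuity up to the threshold, for individual systems and for all Gibbs measures simultaneously. To our knowledge, this is the first result of this kind on an open and dense set of systems.

Let $T_1,\dots,T_k$ be $C^\infty$ maps of $\bbT=\bbR/\bbZ$ with $|T_i'|>1$, let $\theta$ be the shift on $\Sigma=\{1,\dots,k\}^{\bbN}$, and put
\[
F(\omega,x):=(\theta\omega,T_{\omega_1}x).
\]
A H\"older potential $\Phi:\Sigma\times\bbT\to\bbR$ has a unique equilibrium state $\mu_\Phi$ for $F$. We write $\nu_\Phi$ for its marginal on $\bbT$, and
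\[
h:=h_{\mu_\Phi}(F),\qquad \chi:=\int\log|T'_{\omega_1}(x)|\,d\mu_\Phi .
\]
Up to densities bounded above and below, both the annealed measure $\pi$ and the average of the quenched measures over the driving measure in \cite{SVZ} are of the form $\nu_\Phi$, if the driving measure has full support (Remark~\ref{rem:SVZ}).

\begin{maintheorem}\label{thm:A}
For each $k\ge2$ there is an open and dense set of $k$-tuples of $C^\infty$ expanding circle maps for which the following holds for every H\"older potential $\Phi$.
\begin{enumerate}[label={\rm(\roman*)}]
\item The measure $\nu_\Phi$ is exact dimensional and $\dim\nu_\Phi=\min\{1,h/\chi\}$.
\item If $h>\chi$, then $\nu_\Phi$ is absolutely continuous, with density in $L^p$ for some $p>1$.
\item If $h\le\chi$, then $\nu_\Phi$ is singular.
\end{enumerate}
This set contains all tuples
\begin{equation}\label{eq:sine}
T_i(x)=dx+\frac{\eps}{2\pi}\sin 2\pi x+t_i
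\end{equation}
with an integer $d\ge2$, with $0<\eps\le1/2$, and with distinct $t_1,\dots,t_k\in\bbT$.
\end{maintheorem}

For instance, if $\Phi=0$ in \eqref{eq:sine}, then $h=\log kd>\log(d+\eps)\ge\chi$. So an additive noise with two values, however close to each other, makes the annealed measure of maximal entropy absolutely continuous.

\smallskip
Theorem~\ref{thm:A} is derived from a statement about contractions. By a \emph{system} we mean a finite family $(f_a)_{a\in A}$ of $C^\infty$ maps from a compact interval $I$ into its interior, with $0<|f_a'|<1$ and without a common fixed point. For a word $u=u_1\dots u_n$ let $f_u:=f_{u_1}\circ\dots\circ f_{u_n}$. Let $(a_j)_{j\in\bbZ}$ be distributed according to a \emph{Gibbs measure} $\bbP$, that is, the equilibrium state of a H\"older potential on $A^{\bbZ}$. The future determines a point, and the past determines a smooth function on $I$:
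\[
X:=\lim_{n\to\infty}f_{a_1\dots a_n}(x),\qquad
\xi:=\lim_{n\to\infty}\frac{f''_{a_{-n}\dots a_0}}{f'_{a_{-n}\dots a_0}} .
\]
Let $\nu$ be the law of $X$, let $h$ be the entropy of $\bbP$, and let $\chi:=-\int\log|f'_{a_0}(X)|\,d\bbP$. With the notation $J^rg:=(g,g',\dots,g^{(r)})$, we define the \emph{defect}
\[
b:=\inf_{r\ge0}H\big(a_0\,\big|\,X,\,J^r\xi(X)\big).
\]
It measures how much information about the innermost map of a long composition cannot be read off from its non-linearity.

\begin{maintheorem}\label{thm:B}
For every system and every Gibbs measure,
\[
\dim\nu\ge\min\Big\{1,\frac{h-b}{\chi}\Big\}.
\]
If $h-b>\chi$, then $\nu$ is absolutely continuous. Its density $g$ belongs to $L^p$ for some $p>1$ and satisfies $\|g(\cdot+y)-g\|_{L^1}=O(|y|^c)$ for some $c>0$.
\end{maintheorem}

We call a system \emph{separated} if there is $r$ such that $J^r\xi(x)\ne J^r\tilde\xi(x)$ for all $x\in I$ whenever $\xi,\tilde\xi$ come from pasts with different letters $a_0$. Then $b=0$ for every Gibbs measure. The condition does not restrict the overlaps of the intervals $f_a(I)$. For analytic maps it amounts to strong separation of the dual system studied in \cite{BKT}.

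\begin{maintheorem}\label{thm:C}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item Separated systems are open and dense in the $C^\infty$ topology. For each of them and each Gibbs measure, $\dim\nu=\min\{1,h/\chi\}$, and $\nu$ is absolutely continuous if $h>\chi$. The attractor has positive Lebesgue measure if the root of Bowen's equation is greater than $1$.
\item For every $\lambda\in(1/2,1)$ there is $\eps_0>0$ such that, for all $\eps\in(0,\eps_0)$, the maps $x\mapsto\lambda x+\eps x^2\pm1$ on $\{|x|\le2/(1-\lambda)\}$, chosen with equal probabilities, have an absolutely continuous stationary measure.
\end{enumerate}
\end{maintheorem}

Part (ii) includes the Pisot parameters. For affine systems, on the other hand, $\xi=0$ and $b\ge h$, so we obtain nothing about the classical Bernoulli convolutions.

\smallskip
The proof of Theorem~\ref{thm:B} studies the pair $(f_u(x),f_u'(x))$, for a random word $u$, at scales below the length of $f_u(I)$. Two steps alternate. A high order jet of $f_u$ reveals the last letters of $u$, and since $h-b>\chi$ this makes its dimension larger than that of the pair by a fixed amount. Conversely, by the restricted projection theorem of Gan, Guo and Wang \cite{GGW}, at most points $x$ the pair has the same dimension as the jet, up to the maximal value $2$. Hence the pair has dimension $2$, and Plancherel's theorem turns this into smoothness of $\nu$.

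Several ideas are borrowed. Separation of the limit functions attached to different pasts was used by Tsujii \cite{Tsu} and, to high order, by Ren and Shen \cite{RS}. The dimension estimate in Section~\ref{sec:dim} follows the strategy of \cite{Hoc,Rap}. Restricted projections were used to increase dimension along a dynamical system by Lindenstrauss and Mohammadi \cite{LM}, and the passage from almost full dimension to smoothing is modelled on \cite{BG}. The main new step is the induction in Section~\ref{sec:boot}. Theorem~\ref{thm:B} is the combination of Theorems~\ref{thm:dim} and~\ref{thm:ac}, and Theorems~\ref{thm:A} and~\ref{thm:C} are deduced in Section~\ref{sec:app}.

\section{Gibbs measures for systems of contractions}

Until Section~\ref{sec:app} we fix a system and a Gibbs measure, and let $\lambda<1$ be an upper bound for the $|f_a'|$. Logarithms and entropies are to base $2$. We write $x\ll y$ for $x=O(y)$, and $x\asymp y$ if $x\ll y\ll x$. The shift on $A^\bbZ$ is also denoted by $\theta$, the measure of the cylinder of a word $u$ is $p_u$, and
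\[
U_n:=a_{1-n}\dots a_0 .
\]
By invariance, $f_{U_n}(X)=X\circ\theta^{-n}$ has law $\nu$. A sequence of events indexed by $n$ is \emph{very likely} if the probabilities of the complements are $O(2^{-cn})$ for some $c>0$. We use three standard properties of Gibbs measures (\cite{Bow,Kif}).
\begin{enumerate}[label={\rm(G\arabic*)}]
\item $p_{uv}\asymp p_up_v$ for all words $u,v$.
\item $p_{uvw}\,p_v=(1+O(2^{-c|v|}))\,p_{uv}\,p_{vw}$ for some $c>0$ and all words $u,v,w$.
\item For a continuous function and $\eps>0$, it is very likely that its $n$-th Birkhoff average is within $\eps$ of its integral.
\end{enumerate}
Let $\bbQ$ be the product of the laws of the past $(a_j)_{j\le0}$ and the future $(a_j)_{j\ge1}$. By (G1) we have $\bbQ\asymp\bbP$, so the two measures have the same very likely events.

The non-linearity $\cN f:=f''/f'$ satisfies
\begin{equation}\label{eq:cocycle}
\cN f_{wv}=(\cN f_w\circ f_v)\,f_v'+\cN f_v .
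\end{equation}
Hence $\cN f_{U_n}=\sum_{j=0}^{n-1}(\cN f_{a_{-j}}\circ f_{U_j})f'_{U_j}$. From this identity and $f_u''=f_u'\,\cN f_u$, induction on $r$ gives
\begin{equation}\label{eq:dist}
|f_u^{(r+1)}|\ll|f_u'|,\qquad \|\cN f_u\|_{C^r}\ll1,\qquad\|\cN f_{U_n}-\xi\|_{C^r}\ll\lambda^n ,
\end{equation}
with constants depending only on $r$ and the system. In particular the functions $\log|f_u'|$ are uniformly Lipschitz.

\begin{definition}
For $u\in A^n$ let $G_u:=2^{\chi n}f_u$. The word $u$ is \emph{$\eps$-regular} if $2^{-\eps n}\le|G_u'|\le2^{\eps n}$ on $I$ and $p_u\le2^{-(h-\eps)n}$.
\end{definition}

By (G3), for each $\eps>0$ it is very likely that $U_n$ is $\eps$-regular.

\begin{lemma}\label{lem:frostman}
There is $\beta\in(0,1]$ such that $\nu(B)\ll|B|^\beta$ for all intervals $B$.
\end{lemma}

\begin{proof}
As there is no common fixed point, there are words $v,v'$ of the same length $l$ with $f_v(I)\cap f_{v'}(I)=\emptyset$. For some $c\in(0,1)$ and all $u$ of length $jl$, the intervals $f_{uv}(I)$ and $f_{uv'}(I)$ are at distance at least $c^{j+1}$. If $|B|<c^N$ and $j<N$, one of them misses $B$. By (G1), both continuations of $u$ have conditional probability at least some $c'>0$. Therefore $\nu(B)\le(1-c')^N$.
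\end{proof}

Let $\cD_i$ be the partition of $\bbR$ into dyadic intervals of length $2^{-i}$, and let $D_i(x)$ be the element containing $x$. By Feng and Hu \cite{FH}, $\nu$ is exact dimensional. We put $\alpha:=\dim\nu$; covering by cylinders gives $\alpha\le\min\{1,h/\chi\}$. The functions $-\frac1i\log\nu(D_i(x))$ are uniformly integrable, so they converge to $\alpha$ in $L^1(\nu)$. If $\sigma\le C\nu$ is a probability measure, then its entropy $H(\sigma,\cD_i)$ differs from $-\int\log\nu(D_i(x))\,d\sigma$ by at most $\log C$. Thus, for fixed $C$ and uniformly in such $\sigma$,
\begin{equation}\label{eq:entdim}
H(\sigma,\cD_i)=\alpha i+o(i).
\end{equation}

\section{Decoding a word from its non-linearity}

The defect enters the proof only through the following lemma. It says that an approximate jet of the non-linearity confines the last letters of a word to a short list.

\begin{lemma}\label{lem:decode}
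Let $b'>b$. There are $r\ge0$, $C_0\ge1$ and, for $m\in\bbN$ and $(x,z)\in I\times\bbR^{r+1}$, sets $\cL_m(x,z)\subset A^m$ with at most $2^{b'm}$ elements, such that the following event is very likely as $m\to\infty$: for every $n\ge m$,
\[
U_m\in\cL_m(X,z)\quad\text{whenever}\quad|z-J^r\cN f_{U_n}(X)|\le2^{-C_0m}.
\]
\end{lemma}

\begin{proof}
Choose $r$ such that $Z:=(X,J^r\xi(X))$ satisfies $H(a_0|Z)<b'$. Mix the conditional probabilities of $a_0$ given $Z$ with a small multiple of the uniform distribution, and approximate the result in measure by Lipschitz functions. This gives Lipschitz functions $q_a$ on $I\times\bbR^{r+1}$, bounded away from $0$, with
\[
\sum_{a\in A}q_a=1,\qquad -\int\log q_{a_0}(Z)\,d\bbP<b' .
\]
Solving \eqref{eq:cocycle} for $\cN f_w$ and differentiating, we obtain smooth self-maps $\Psi_a$ of $I\times\bbR^{r+1}$ such that, for all words $w$,
\[
\Psi_a\big(x,J^r\cN f_{wa}(x)\big)=\big(f_a(x),J^r\cN f_w(f_a(x))\big).
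\]
For $\zeta_0=(x,z)$ and $v=v_{m-1}\dots v_1v_0\in A^m$, put
\[
\zeta_{j+1}:=\Psi_{v_j}(\zeta_j),\qquad q(v|x,z):=\prod_{j=0}^{m-1}q_{v_j}(\zeta_j).
\]
Then $q(\cdot|x,z)$ is a probability vector on $A^m$, so the set
\[
\cL_m(x,z):=\{v:q(v|x,z)\ge2^{-b'm}\}
\]
has at most $2^{b'm}$ elements.

Take $v=U_m$ and $x=X$. If $z=J^r\cN f_{U_n}(X)$, then $\zeta_j$ is within $O(\lambda^{n-j})$ of $Z\circ\theta^{-j}$ by \eqref{eq:dist}. These points lie in a fixed bounded set, near which the $\Psi_a$ are Lipschitz. So if $C_0$ is large, changing $z$ by at most $2^{-C_0m}$ changes each $\zeta_j$ by at most $2^{-m}$. For all such $z$,
\[
-\log q(U_m|X,z)=-\sum_{j=0}^{m-1}\big(\log q_{a_0}(Z)\big)\circ\theta^{-j}+O(1).
\]
By (G3), it is very likely that this is at most $b'm$.
\end{proof}

\section{Dimension}\label{sec:dim}

We first show that, if $\alpha<1$, the choice of $u$ has almost no influence on $f_u(X)$ below the scale of the cylinder. We then compare this with Lemma~\ref{lem:decode}. For a probability measure $\mu$ on $\bbR$, let $\mu_D$ be its normalised restriction to $D$ and set
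\[
e_{i,q}(\mu,x):=\tfrac1qH(\mu_{D_i(x)},\cD_{i+q})\in[0,1].
\]
If $\mu$ is supported on a fixed bounded interval, a telescoping sum gives
\begin{equation}\label{eq:tele}
H(\mu,\cD_l)=\sum_{i=1}^l\int e_{i,q}(\mu,\cdot)\,d\mu+O(q).
\end{equation}

\begin{theorem}[{Hochman \cite[Theorem 2.7]{Hoc}}]\label{thm:hochman}
For $\eps>0$ and $q\in\bbN$ there is $\tau>0$ such that the following holds for all large $l$. Let $\mu,\mu'$ be probability measures on $[0,1]$ with $H(\mu*\mu',\cD_l)<H(\mu,\cD_l)+\tau l$. Then there are disjoint sets $S_1,S_2\subset\{1,\dots,l\}$ with $\#(S_1\cup S_2)>(1-\eps)l$ and
\begin{align*}
\mu\{e_{i,q}(\mu,\cdot)>1-\eps\}&>1-\eps\quad\text{for }i\in S_1,\\
\mu'\{e_{i,q}(\mu',\cdot)<\eps\}&>1-\eps\quad\text{for }i\in S_2.
\end{align*}
\end{theorem}

For $\eps\le1/2$, this conclusion and \eqref{eq:tele} imply
\begin{equation}\label{eq:inverse}
H(\mu',\cD_l)\le3\eps l+2\sum_{i=1}^l\mu\{e_{i,q}(\mu,\cdot)>1-\eps\}+O(q).
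\end{equation}

\begin{lemma}\label{lem:unsat}
If $0<\eps<1-\alpha$, then
\[
\lim_{q\to\infty}\limsup_{N\to\infty}\frac1N\sum_{i=1}^N\nu\{e_{i,q}(\nu,\cdot)>1-\eps\}=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:entdim} and \eqref{eq:tele}, the mean of $e_{i,q}(\nu,x)$ over $x$ and $i\le N$ tends to $\alpha$. So it suffices to show that $\int(\alpha-e_{i,q}(\nu,\cdot))^+d\nu\to0$ as $q\to\infty$, uniformly in $i$.

Let $W=a_1\dots a_j$, where $j$ is minimal with $\sup|f_W'|\le2^{-i}$. Then $|f_W'|\asymp2^{-i}$, and $f_W(I)$ meets boundedly many elements of $\cD_i$. Fix $\eta>0$. Outside an event of probability $O(\eta)$, the interval $D_i(X)$ has conditional probability at least $\eta$ given $W$. In that case, by (G1), the law of $X$ given $W$ and $D_i(X)$ is the image under $f_W$ of a probability measure bounded by $O(\eta^{-1})\nu$. By \eqref{eq:entdim}, its entropy with respect to $\cD_{i+q}$ is $\alpha q+o(q)$. Concavity of entropy now bounds the integral by $O(\eta)+o(1)$, and $\eta$ is arbitrary.
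\end{proof}

\begin{proposition}\label{prop:noexcess}
Suppose that $\alpha<1$. Let $Y:=f_{U_n}(X)$ and $t:=\lfloor\chi n\rfloor$. Then, with respect to $\bbQ$ and for every $C\in\bbN$,
\[
H\big(D_{Cn}(Y)\,\big|\,X,D_t(Y)\big)=o(n).
\]
\end{proposition}

\begin{proof}
Fix $\eta>0$ and let $l:=\lfloor\eta n\rfloor$. For a real number $y\neq0$, define $\langle y\rangle$ by keeping the sign of $y$ and rounding $\log|y|$ down to a multiple of $2^{-l}$. The variable $K:=\langle f'_{U_n}(X)\rangle$ takes $O(n2^l)$ values. We claim that, for each fixed $j\ge1$ and $m:=jl$,
\begin{equation}\label{eq:window}
H\big(D_{t+m+l}(Y)\,\big|\,X,K,D_{t+m}(Y)\big)=o(n).
\end{equation}
Summing over $1\le j\le2C/\eta$ then bounds the entropy in the statement by $H(K)+l+o(n)\le2\eta n+o(n)$, which proves the proposition.

\subsubsection*{(1) Linearisation}
Let $x_0$ be the left endpoint of $D_m(X)$, which lies in $I$ for large $n$. Put
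\[
\kappa:=\langle f'_{U_n}(x_0)\rangle,\quad S:=2^m(X-x_0),\quad B:=2^mf_{U_n}(x_0)/\kappa,\quad V:=B-\lfloor B\rfloor,
\]
and $\Gamma:=(x_0,\kappa,\lfloor B\rfloor)$. Given $\Gamma$, the variables $S$ and $V$ are independent under $\bbQ$, and the law of $S$ is $\nu_{D_m(x_0)}$ rescaled to $[0,1)$. Since $m\ge l$, \eqref{eq:dist} gives
\[
Y=2^{-m}\kappa\big(\lfloor B\rfloor+S+V+O(2^{-l})\big),\qquad\kappa/K=1+O(2^{-l}).
\]
Moreover $|\kappa|=2^{-t+o(n)}$ on an event of probability $1-o(1)$. On this event, in each of the following expressions the condition leaves only $2^{o(n)}$ values for the variable in front of it. These variables take $2^{O(n)}$ values in all, so each of
\begin{equation}\label{eq:four}
\begin{gathered}
H(D_{t+m}(Y)\,|\,\Gamma),\qquad H(D_l(S+V)\,|\,\Gamma,D_{t+m+l}(Y)),\\
H(\Gamma\,|\,X,K,D_{t+m}(Y)),\qquad H(D_{t+m+l}(Y)\,|\,X,\Gamma,D_l(V))
\end{gathered}
\end{equation}
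is $o(n)$.

\subsubsection*{(2) The inverse theorem}
The law of $Y$ under $\bbQ$ is $O(\nu)$. By the first line of \eqref{eq:four} and by \eqref{eq:entdim},
\begin{align*}
H(D_l(S+V)\,|\,\Gamma)&\le H(D_{t+m+l}(Y)\,|\,D_{t+m}(Y))+o(n)\\
&=\alpha l+o(n)=H(D_l(S)\,|\,\Gamma)+o(n).
\end{align*}
Convolution decreases entropy by at most $O(1)$. Hence, for each $\tau>0$, the conditional laws of $S$ and $V$ satisfy the hypothesis of Theorem~\ref{thm:hochman} with probability $1-o(1)$. Let $0<\eps<(1-\alpha)/2$. Taking expectations in \eqref{eq:inverse}, we obtain for each fixed $q$
\[
H(D_l(V)\,|\,\Gamma)\le3\eps l+2\sum_{i=m+1}^{m+l}\nu\{e_{i,q}(\nu,\cdot)>1-\eps\}+o(n).
\]
As $m/l$ is fixed, Lemma~\ref{lem:unsat} shows that the sum is at most $\eps l$ for suitable $q$ and all large $n$. Thus $H(D_l(V)|\Gamma)=o(n)$, and the second line of \eqref{eq:four} yields \eqref{eq:window}.
\end{proof}

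\begin{theorem}\label{thm:dim}
We have $\alpha\ge\min\{1,(h-b)/\chi\}$.
\end{theorem}

\begin{proof}
Suppose that $\alpha<1$. Let $b'>b$, take $r$ and $C_0$ from Lemma~\ref{lem:decode}, and let $M$ be a large integer. Choose $r+3$ futures, independent of the past, which share their first $Mn$ letters and are conditionally independent given these. Let $X_1,\dots,X_{r+3}$ be the corresponding points and let $Y_i:=f_{U_n}(X_i)$. Each pair $(U_n,X_i)$ is distributed as $(U_n,X)$ under $\bbQ$.

The $X_i$ lie in an interval of length $O(\lambda^{Mn})$. By (G1) and Lemma~\ref{lem:frostman}, there is $M'$ such that they are $2^{-M'n}$-separated with probability $1-o(1)$. In that case, let $C$ be large in terms of $M$, $M'$ and $r$, and let $P$ be the polynomial of degree at most $r+2$ whose value at $X_i$ is the left endpoint of $D_{Cn}(Y_i)$. By Lagrange's formula, $P$ is within $O(\lambda^{Mn})$ in $C^{r+2}(I)$ of the polynomial interpolating the exact values $Y_i$. By Rolle's theorem and \eqref{eq:dist}, it follows that
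\[
J^{r+2}P(X_1)=J^{r+2}f_{U_n}(X_1)+O(\lambda^{Mn}).
\]
Since $1/|f'_{U_n}|\le2^{O(n)}$, this determines $J^r\cN f_{U_n}(X_1)$ up to $2^{-C_0n}$, provided $M$ is large. Lemma~\ref{lem:decode} with $m=n$ gives
\[
H\big(U_n\,\big|\,(X_i,D_{Cn}(Y_i))_{i\le r+3}\big)\le b'n+o(n).
\]
For large $M$ we also have $|Y_i-Y_1|\le2^{-t}$. Therefore, by Proposition~\ref{prop:noexcess} and \eqref{eq:entdim},
\begin{align*}
hn&\le H(U_n\,|\,X_1,\dots,X_{r+3})\\
&\le b'n+H(D_t(Y_1))+\sum_iH\big(D_{Cn}(Y_i)\,\big|\,X_i,D_t(Y_i)\big)+o(n)\\
&=(b'+\alpha\chi)n+o(n).
\end{align*}
Letting $b'\to b$ completes the proof.
\end{proof}

\section{Non-concentration below the cylinder scale}\label{sec:boot}

In this section and the next we assume that $h-b>\chi$. Then $\alpha=1$ by Theorem~\ref{thm:dim}. We fix $b'>b$ with
\[
\Delta:=h-b'-\chi>0,
\]
take $r$ and $C_0$ from Lemma~\ref{lem:decode}, and set $s_0:=\min\{1,\Delta/4\}$.

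\subsection{The cylinder scale}
We need the equality $\alpha=1$ with exponentially small exceptional sets.

\begin{lemma}\label{lem:base}
\leavevmode
\begin{enumerate}[label={\rm(\roman*)}]
\item For each $\eps>0$ there are sets $\cU_n\subset A^n$ such that $U_n\in\cU_n$ is very likely and, for all large $n$ and all intervals $B$ of length $2^{-\chi n}$,
\[
\sum\{p_u:u\in\cU_n,\ f_u(I)\cap B\ne\emptyset\}\le2^{-(\chi-\eps)n}.
\]
\item For each $\eta>0$ there is $c>0$ such that every union of $O(\delta^{\eta-1})$ intervals of length $\delta<1$ has $\nu$-measure $O(\delta^c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove (i) for small $\eps$ and with $O(\eps)$ in the exponent. Let $\cV$ be the set of $\eps$-regular words $v$ of length $l$ for which the $2^{-(\chi-2\eps)l}$-neighbourhood of $f_v(I)$ has $\nu$-measure at most $2^{-(\chi-3\eps)l}$. As $\alpha=1$, the probability $\eta_l$ that $U_l\notin\cV$ tends to $0$ as $l\to\infty$. For large $l$, all intervals $f_v(I)$ with $v\in\cV$ which contain a given point $y$ lie in the above neighbourhood of any one of them. So
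\begin{equation}\label{eq:oneblock}
\sum\{p_v:v\in\cV,\ y\in f_v(I)\}\le2^{-(\chi-3\eps)l}.
\end{equation}

Cut a word of length $n$ into $N:=\lfloor n/l\rfloor$ blocks $v_1,\dots,v_N$ of length $l$, followed by a remainder. Let $\cU_n$ consist of the $\eps$-regular words with at least $(1-\eps)N$ blocks in $\cV$. With $C$ the constant in (G1), the condition on the blocks fails with probability at most $2^N(C\eta_l)^{\eps N}$. This is exponentially small if $l$ is large.

If $y\in f_u(I)$, then $f^{-1}_{v_1\dots v_{j-1}}(y)\in f_{v_j}(I)$ for every $j$. Fix the positions of the blocks which lie in $\cV$, and reveal the blocks from left to right. By (G1) and \eqref{eq:oneblock},
\[
\sum\{p_u:u\in\cU_n,\ y\in f_u(I)\}\le2^N\big(C2^{-(\chi-3\eps)l}\big)^{(1-\eps)N}\le2^{-(\chi-O(\eps))n}
\]
for large $l$ and $n$. By regularity, there is a set of $O(2^{\eps n})$ points which meets every $f_u(I)$ that intersects $B$, $u\in\cU_n$. This proves (i).

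For (ii), apply (i) with $\eps=\eta\chi/2$ and $2^{-\chi n}\asymp\delta$.
\end{proof}

\subsection{Increasing the dimension}

\begin{definition}
Let $j\ge1$ and $\gamma\ge0$. We say that $\NC(j,\gamma)$ holds if, for all $s\in[0,s_0]$ and $\eps>0$, there are Borel sets $\cG_n\subset A^n\times I$ such that $(U_n,X)\in\cG_n$ is very likely and
\[
\sum\{p_u:(u,x)\in\cG_n,\ J^jG_u(x)\in Q\}\le2^{-(\chi+\gamma s-\eps)n}
\]
for all large $n$, all $x\in I$ and all cubes $Q\subset\bbR^{j+1}$ of side $2^{-sn}$.
\end{definition}

Lemma~\ref{lem:base} gives $\NC(1,0)$. It also gives the case $s=0$ for all $j$ and $\gamma$, so only $s>0$ has to be considered below.

\begin{lemma}\label{lem:gain}
If $\NC(1,\gamma)$ holds with $\gamma\le2$, then so does $\NC(r+2,\gamma+\Delta/(4C_0))$.
\end{lemma}

\begin{proof}
Fix $s\in(0,s_0]$, let $\eps$ be small compared with $s$, and let $\cG_n$ be given by $\NC(1,\gamma)$. Put $m:=\lfloor sn/(2C_0)\rfloor$, and write $u\in A^n$ as $u=wv$ with $|v|=m$. Let $\cG_n'$ be the set of pairs $(u,x)$ such that
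\begin{enumerate}[label={\rm(\alph*)}]
\item $u$ and $v$ are $\eps$-regular,
\item $v\in\cL_m(x,z)$ for all $z$ with $|z-J^r\cN f_u(x)|\le2^{-C_0m}$,
\item $(w,f_v(x))\in\cG_{n-m}$.
\end{enumerate}
By Lemma~\ref{lem:decode} and the shift invariance of $\bbP$, it is very likely that $(U_n,X)\in\cG_n'$.

Fix $x$ and a cube $Q$ of side $2^{-sn}$, and consider the words $u$ with $(u,x)\in\cG'_n$ and $J^{r+2}G_u(x)\in Q$. The vector $J^r\cN f_u(x)$ is a fixed polynomial function of $1/G_u'(x)$ and $G_u''(x),\dots,G_u^{(r+2)}(x)$. By (a) and \eqref{eq:dist}, these quantities are $O(2^{\eps n})$. Hence the vectors $J^r\cN f_u(x)$ differ from each other by at most $2^{-sn+O(\eps n)}\le2^{-C_0m}$. By (b), all suffixes $v$ belong to a single list of at most $2^{b'm}$ words.

For each such $v$, the points
\[
J^1G_w(f_v(x))=\big(2^{-\chi m}G_u(x),\ G_u'(x)/G_v'(x)\big)
\]
are covered by $O(2^{\eps n})$ squares of side $2^{-s(n-m)}$. By (G1), (a) and (c), the total weight of our words is
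\begin{align*}
&\ll2^{b'm}\cdot2^{-(h-\eps)m}\cdot2^{\eps n}\cdot2^{-(\chi+\gamma s-\eps)(n-m)}\\
&=2^{-(\chi+\gamma s-2\eps)n-(\Delta-\gamma s)m}.
\end{align*}
Since $\gamma s\le\Delta/2$, we have $(\Delta-\gamma s)m\ge\Delta sn/(4C_0)-O(1)$.
\end{proof}

\subsection{Returning to the first derivative}
Identify polynomials of degree at most $q$ with their coefficient vectors in $\bbR^{q+1}$. A \emph{$\delta$-plank} is a set
\[
\{P\in[-1,1]^{q+1}:(P(t),P'(t))\in Q\},
\]
labelled by a parameter $t\in\delta\bbZ\cap[0,1]$ and a half-open square $Q$ of the grid $\delta\bbZ^2$. The following is the discretised restricted projection theorem, in the case of projections to the osculating planes of the moment curve. We write $|\Theta|$ for the total mass of a measure.

\begin{theorem}[{Gan, Guo and Wang \cite[Theorem 2.1]{GGW}}]\label{thm:GGW}
Let $q\ge2$, $\gamma\in(0,2)$ and $\eps>0$. There is $\eta>0$ such that the following holds for all small $\delta$. Let $\Theta$ be a measure on $[-1,1]^{q+1}$ which gives mass at most $\varrho^\gamma$ to every ball of radius $\varrho\ge\delta$. If $\mathbb W$ is a collection of $\delta$-planks such that each point in the support of $\Theta$ belongs to at least $\delta^{\eta-1}$ of them, then
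\[
\#\mathbb W\ge|\Theta|\,\delta^{-1-\gamma+\eps}.
\]
\end{theorem}

\begin{lemma}\label{lem:project}
If $\NC(j,\gamma)$ holds with $0<\gamma<2$, then so does $\NC(1,\gamma)$.
\end{lemma}

\begin{proof}
Fix $s\in(0,s_0]$ and $\eps>0$, and put $\delta:=2^{-sn}$. Apply the hypothesis with each of the finitely many values in $\eps\bbZ\cap[0,s]$ in place of $s$, intersect the resulting sets, and keep only $\eps$-regular words. We obtain sets $\cG_n$ such that $(U_n,X)\in\cG_n$ is very likely and, for all $x$ and all cubes $Q$ of side $\varrho\in[\delta,1]$,
\begin{equation}\label{eq:allscales}
\sum\{p_u:(u,x)\in\cG_n,\ J^jG_u(x)\in Q\}\le2^{-(\chi-3\eps)n}\varrho^\gamma .
\end{equation}

\subsubsection*{(1) Reduction to polynomials}
Divide $I$ into intervals $E$ of equal length $\ell\asymp2^{-2\eps n}$. In each $E$ choose a point $x_E$ which minimises $\sum\{p_u:(u,x)\notin\cG_n\}$; this function of $x$ takes finitely many values. Let $\cU_E:=\{u:(u,x_E)\in\cG_n\}$. By independence under $\bbQ$,
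\begin{equation}\label{eq:bestpoint}
\sum_E\bbQ(X\in E,\ U_n\notin\cU_E)\le\bbQ\big((U_n,X)\notin\cG_n\big).
\end{equation}

Fix an integer $q>j+2+s/\eps$. For $E$ with left endpoint $e$ and for $u\in\cU_E$, write the Taylor polynomial of degree $q$ at $0$ of $t\mapsto G_u(e+\ell t)$ as $y_u+P_u(t)$, with $y_u\in\bbZ$ and $P_u(0)\in[0,1)$. By regularity and \eqref{eq:dist}, $P_u\in[-1,1]^{q+1}$ for large $n$, and
\begin{equation}\label{eq:taylor}
G_u^{(i)}(e+\ell t)=\ell^{-i}(y_u+P_u)^{(i)}(t)+O(\delta)\qquad(0\le i\le j,\ 0\le t\le1).
\end{equation}
For $y\in\bbZ$, let $\Theta_{E,y}$ be the sum of the point masses $p_u$ at $P_u$, over all $u\in\cU_E$ with $y_u=y$. If these $P_u$ range over a ball of radius $\varrho\in[\delta,1]$, then by \eqref{eq:taylor} the jets $J^jG_u(x_E)$ lie in a cube of side $O(\ell^{-j}\varrho)$. Cover this cube by $O(\ell^{-j(j+1)})$ cubes of side $\varrho$ and use \eqref{eq:allscales}. It follows that, for large $n$, every ball of radius $\varrho\ge\delta$ has $\Theta_{E,y}$-measure at most $K\varrho^\gamma$, where
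\[
K:=2^{-(\chi-C_j\eps)n}
\]
and $C_j$ depends only on $j$.

\subsubsection*{(2) Removal of heavy planks}
Fix $E$ and $y$, and call a $\delta$-plank \emph{heavy} if its $\Theta_{E,y}$-measure exceeds $K\delta^{\gamma-2\eps}$. Planks with the same parameter are disjoint, so the number of heavy planks is at most
\[
2K^{-1}|\Theta_{E,y}|\,\delta^{-1-\gamma+2\eps}.
\]
Take $\eta$ from Theorem~\ref{thm:GGW}, and let $\Theta'$ be the restriction of $\Theta_{E,y}$ to the atoms which belong to at least $\delta^{\eta-1}$ heavy planks. Applying that theorem to $\Theta'/K$ gives
\begin{equation}\label{eq:fewbad}
|\Theta'|\le2\delta^\eps|\Theta_{E,y}|.
\end{equation}

For $x\in E$, let $t(x)$ be $(x-e)/\ell$ rounded down to a multiple of $\delta$. Let $\cG_n'$ consist of the pairs $(u,x)$ such that, for the interval $E$ containing $x$, we have $u\in\cU_E$ and the plank with parameter $t(x)$ through $P_u$ is not heavy for $\Theta_{E,y_u}$.

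We check that $(U_n,X)\in\cG_n'$ is very likely. The cases in which $u\notin\cU_E$, or $P_u$ belongs to at least $\delta^{\eta-1}$ heavy planks, have exponentially small $\bbQ$-probability by \eqref{eq:bestpoint} and \eqref{eq:fewbad}. For fixed $u$, the remaining points $x\in I$ with $(u,x)\notin\cG_n'$ are covered by $O(\delta^\eta/(\ell\delta))$ intervals of length $\ell\delta$. As $\delta$ is comparable to a fixed power of $\ell\delta$, they have exponentially small $\nu$-measure by Lemma~\ref{lem:base}(ii).

\subsubsection*{(3) Conclusion}
Fix $x$ and a square $Q$ of side $\delta$, and consider the words $u$ with $(u,x)\in\cG_n'$ and $J^1G_u(x)\in Q$. By \eqref{eq:taylor}, there are $O(1)$ possible values of $y_u$. For each of them, $P_u$ lies in one of $O(1)$ planks with parameter $t(x)$, none of which is heavy. The total weight is therefore
\[
\ll K\delta^{\gamma-2\eps}\le2^{-(\chi+\gamma s-(C_j+2)\eps)n}.
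\]
As $\eps$ is arbitrary, this is $\NC(1,\gamma)$.
\end{proof}

\begin{proposition}\label{prop:full}
$\NC(1,2)$ holds.
\end{proposition}

\begin{proof}
The property $\NC(j,\gamma)$ becomes weaker as $\gamma$ decreases. Starting from $\NC(1,0)$ and applying Lemmas~\ref{lem:gain} and~\ref{lem:project} finitely many times, we obtain $\NC(1,\gamma)$ for every $\gamma<2$. Since the definition allows an arbitrary loss $\eps$, this implies $\NC(1,2)$.
\end{proof}

\section{Absolute continuity}

Let $\phi$ be a smooth probability density with compact support. Put $\phi_\delta(x):=\delta^{-1}\phi(x/\delta)$ and $\psi_\delta:=\phi_\delta-\phi_{2\delta}$.

\begin{theorem}\label{thm:ac}
If $h-b>\chi$, there is $c>0$ such that $\|\psi_\delta*\nu\|_{L^1}\ll\delta^c$ for $0<\delta<1$. Consequently $\nu$ has a density with the properties stated in Theorem~\ref{thm:B}.
\end{theorem}

\begin{proof}
Let $s:=s_0$, let $\eps>0$ be small, and take the sets $\cG_n$ from $\NC(1,2)$. We may assume that they involve only $\eps$-regular words. Given a small $\delta$, choose $n$ and $m$ with
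\[
\delta\asymp2^{-(\chi+3s/4)n},\qquad m:=\lfloor sn/(2\chi)\rfloor .
\]
Constants implied in $O(\eps n)$ below do not depend on $\eps$.

\subsubsection*{(1) Reduction to affine maps}
For $v\in A^m$, let $\nu_v$ be the law of $X$ given $a_1\dots a_m=v$. By (G2), the law $\nu$ of $f_{U_n}(X)$ differs from
\[
\sum_{v\in A^m}p_v\sum_{u\in A^n}\frac{p_{uv}}{p_v}\,(f_u)_*\nu_v
\]
by an exponentially small amount in total variation. Choose $x_v\in f_v(I)$ which minimises $\sum\{p_u:(u,x)\notin\cG_n\}$. Discard the terms in which $v$ is not $\eps$-regular or $(u,x_v)\notin\cG_n$. By (G1), and as in \eqref{eq:bestpoint}, the discarded mass is exponentially small.

Fix an $\eps$-regular $v$, so that $|f_v'|=2^{-sn/2+O(\eps n)}$. For each remaining $u$, spread the mass $p_{uv}/p_v\ll p_u$ uniformly over the square of side $2^{-(\chi+s)n}$ centred at $(f_u(x_v),f_u'(x_v))$. This gives a density $\vartheta(y,\kappa)$ of total mass at most $1$. By $\NC(1,2)$ and regularity,
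\begin{equation}\label{eq:theta}
\|\vartheta\|_\infty\ll2^{(\chi+\eps)n},\qquad\vartheta(y,\kappa)=0\ \text{ for }\ |\kappa|>\kappa_0:=2^{1-(\chi-\eps)n}.
\end{equation}
Let $\mu_v$ be the image of $\vartheta(y,\kappa)\,dy\,d\kappa\,d\nu_v(x)$ under $(y,\kappa,x)\mapsto y+\kappa(x-x_v)$. If $x\in f_v(I)$ and $(y,\kappa)$ lies in the square attached to $u$, then Taylor's formula and \eqref{eq:dist} give
\[
|f_u(x)-y-\kappa(x-x_v)|\le2^{-(\chi+s)n+O(\eps n)}\ll\delta\,2^{-sn/4+O(\eps n)} .
\]
Since $\|\psi_\delta'\|_{L^1}\ll1/\delta$, such displacements change the convolution with $\psi_\delta$ by an exponentially small amount in $L^1$. The functions $\psi_\delta*\mu_v$ are supported in a fixed bounded interval. So it remains to show that $\|\psi_\delta*\mu_v\|_{L^2}$ is exponentially small, uniformly in $v$.

\subsubsection*{(2) The Fourier estimate}
Let $\hat\vartheta(t,\kappa)$ be the Fourier transform of $\vartheta$ in the first variable. Then $|\hat\mu_v(t)|\le\int|\hat\vartheta(t,\kappa)|\,|\hat\nu_v(t\kappa)|\,d\kappa$. For a probability measure $\sigma$ and $T>0$, integration against a Gaussian gives the standard bound
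\[
\frac1T\int_{-T}^T|\hat\sigma|^2\ll\sup_{|B|=1/T}\sigma(B),
\]
where $B$ runs through intervals. Hence, by the Cauchy--Schwarz inequality,
\[
|\hat\mu_v(t)|^2\ll\kappa_0\,M(t)\int|\hat\vartheta(t,\kappa)|^2d\kappa,\qquad M(t):=\sup_{|B|=1/(\kappa_0|t|)}\nu_v(B)\le1 .
\]

If $|t|\le2^{(\chi+5s/8)n}$, then $|\hat\psi_\delta(t)|\ll\delta|t|\ll2^{-sn/8}$. For larger $|t|$ we have $1/(\kappa_0|t|)\le2^{-5sn/8}$. By (G1), $\nu_v$ is bounded by a constant multiple of $(f_v)_*\nu$, so Lemma~\ref{lem:frostman} gives $M(t)\le2^{-\beta sn/8+O(\eps n)}$. In both cases
\[
|\hat\psi_\delta(t)|^2M(t)\le2^{-\beta sn/8+O(\eps n)} .
\]
By \eqref{eq:theta}, $\kappa_0\|\vartheta\|_{L^2}^2\le\kappa_0\|\vartheta\|_\infty\ll2^{2\eps n}$. Plancherel's theorem now yields
\[
\|\psi_\delta*\mu_v\|_{L^2}^2\le2^{-\beta sn/8+O(\eps n)} .
\]
For $\eps$ small compared with $\beta s$, this proves the first assertion.

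\subsubsection*{(3) The density}
The functions $\phi_{2^{-i}}*\nu$ converge geometrically in $L^1$, and their limit $g$ is a density for $\nu$. Interpolation with the bound $\|\psi_\delta*\nu\|_\infty\ll1/\delta$ shows that they also converge in $L^p$ for $1<p<1+c$. Finally, $\|g(\cdot+y)-g\|_{L^1}\ll|y|/\delta+\delta^c$ for dyadic $\delta$, and we take $\delta\asymp|y|^{1/2}$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Separated systems}
For analytic maps, separation can be checked by locating singularities in the complex plane.

\begin{lemma}\label{lem:sep}
Let $\Omega\subsetneq\bbC$ be a domain containing $I$. Suppose that each $f_a$ extends to a univalent map of $\Omega$ into itself whose image has positive distance from $\partial\Omega$. If
\[
\frac{|\cN f_a-\cN f_{a'}|}{|f_a'|+|f_{a'}'|}
\]
is unbounded on $\Omega$ whenever $a\ne a'$, then the system is separated.
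\end{lemma}

\begin{proof}
By Koebe's theorem, $|\cN f_u(z)|\le4/\operatorname{dist}(z,\partial\Omega)$ for all words $u$. By Vitali's theorem, every $\xi$ extends holomorphically to $\Omega$, and \eqref{eq:cocycle} gives $|\xi-\cN f_{a_0}|\ll|f'_{a_0}|$ there. So pasts with different letters $a_0$ give different holomorphic functions. The sets of triples, formed by two such pasts and a point $x\in I$ with $J^r\xi(x)=J^r\tilde\xi(x)$, are compact and decrease with $r$. Their intersection is empty, hence one of them is empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(i) The estimates \eqref{eq:dist} are locally uniform in the system. Thus $J^r\xi(x)$ depends continuously on the system, the past and $x$, and separation is open by compactness.

For density we may assume that the $f_a$ are polynomials. Let $\Omega$ be the $w$-neighbourhood of $I$ in $\bbC$. For small $w$, we have $|f_a'|<1$ and $\operatorname{Re}f_a'\neq0$ on the convex set $\overline\Omega$. Then $f_a$ is univalent on $\Omega$ and maps it compactly into itself. Choose distinct points $t_a\in I$ and replace $f_a$ by
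\[
f_a(z)+\eps\big(w^2+(z-t_a)^2\big)^{3/2}.
\]
The added term is holomorphic on $\Omega$, with bounded first derivative. So the properties above persist for small $\eps>0$, and the new system converges to the old one in $C^\infty(I)$ as $\eps\to0$. The new function $\cN f_a$ is unbounded precisely near $t_a\pm iw$, and Lemma~\ref{lem:sep} applies.

For a separated system $b=0$, so the assertions about $\nu$ follow from Theorem~\ref{thm:B}. If $s$ is the root of Bowen's equation, the equilibrium state of $s\log|f'_{a_0}(X)|$ has $h=s\chi$. For $s>1$ it projects to an absolutely continuous measure on the attractor.

(ii) The substitution $z=\eps x$ turns the maps into $g\pm\eps$, where $g(z)=\lambda z+z^2$. Consider the system $f_\pm(z):=g(z\pm\eps)$ on a small interval around $0$. If $\nu$ is its stationary measure, then that of $g\pm\eps$ is the average of the translates of $\nu$ by $\pm\eps$. Moreover $h=\log2$, and $\chi\to\log(1/\lambda)<\log2$ as $\eps\to0$. So it suffices to show that $(f_\pm)$ is separated for small $\eps>0$.

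Let $\Omega_0$ be the maximal linearisation disc of $g$ at $0$. By \cite[Lemma 8.5]{Mil}, $g$ is univalent on $\Omega_0$, maps it compactly into itself, and the critical point $-\lambda/2$ lies on the Jordan curve $\partial\Omega_0$. By symmetry with respect to the real axis, $(-\lambda/2,0]\subset\Omega_0$. Let $\Omega$ be the component of $(\Omega_0+\eps)\cap(\Omega_0-\eps)$ containing $0$. For small $\eps$, both maps $f_\pm$ are univalent on $\Omega$ and send it into $g(\Omega_0)$, which is relatively compact in $\Omega$. At the boundary point $-\lambda/2+\eps$, the function $\cN f_-$ has a pole and $\cN f_+$ does not. Lemma~\ref{lem:sep} completes the proof.
\end{proof}

\subsection{Annealed equilibrium states}
Let $T_1,\dots,T_k$ be expanding circle maps of degrees $d_i$, with lifts $\tilde T_i$. On a large interval $I\supset[0,1]$, the maps
\[
f_{(i,c)}(x):=\tilde T_i^{-1}(x+c),\qquad 1\le i\le k,\quad c\in\{0,\dots,|d_i|-1\},
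\]
form a system. We call the tuple \emph{separated} if this system is separated for some choice of the lifts and of $I$.

\begin{example}\label{ex:sine}
The tuples \eqref{eq:sine} are separated. To see this, put $T(z):=dz+\frac\eps{2\pi}\sin2\pi z$ and define $y_0>0$ by $\eps\cosh2\pi y_0=d$. On the strip $|\operatorname{Im}z|<y_0$ we have $\operatorname{Re}T'>0$, so $T$ is univalent there. On the boundary of this strip,
\[
|\operatorname{Im}T|\ge w:=dy_0-\tfrac\eps{2\pi}\sinh2\pi y_0,
\]
with equality only at the simple critical points $\frac12+\bbZ\pm iy_0$. As $d/\eps\ge4$, we have $2\pi y_0>2$, and hence $2\pi w>d(2\pi y_0-1)>2\pi y_0$.

Thus $T^{-1}$ maps $\Omega:=\{|\operatorname{Im}z|<w\}$ univalently into a narrower strip. It extends conformally across $\partial\Omega$ except at the points $\frac d2+d\bbZ\pm iw$. At a small distance $\varrho$ from one of these points, its derivative has size $\varrho^{-1/2}$ and its non-linearity has size $\varrho^{-1}$. The exceptional points of the different maps $f_{(i,c)}=T^{-1}(\cdot+c-t_i)$ are distinct, so Lemma~\ref{lem:sep} applies.
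\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We show that the set of separated tuples has the required properties. It is open as before, and it contains \eqref{eq:sine} by Example~\ref{ex:sine}.

For density we may assume that the $T_i$ are analytic. On the closure of a thin strip $\Omega=\{|\operatorname{Im}z|<w\}$, the derivatives of the $\tilde T_i^{-1}$ have modulus less than $1$ and non-zero real part. Choose $t_1,\dots,t_k$ distinct modulo $1$, and add to $\tilde T_i^{-1}$ the $d_i$-periodic function
\[
\eps\Big(\cosh\frac{2\pi w}{d_i}-\cos\frac{2\pi(z-t_i)}{d_i}\Big)^{3/2}.
\]
For small $\eps>0$, the result is the inverse lift of an expanding circle map close to $T_i$, and it maps $\Omega$ univalently into a narrower strip, with bounded derivative. The new function $\cN f_{(i,c)}$ is unbounded precisely near the points of $\partial\Omega$ with real part in $t_i-c+d_i\bbZ$. These sets are disjoint, and Lemma~\ref{lem:sep} applies.

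Now let $\Phi$ be H\"older. Define $\iota:A^\bbN\to\Sigma\times\bbT$ by sending $(a_j)=((\omega_j,c_j))$ to $(\omega,X\bmod1)$. This map is H\"older and satisfies $\iota\circ\theta=F\circ\iota$. It sends the preimages of a sequence bijectively onto the preimages of its image, so it intertwines the transfer operators of $\Phi\circ\iota$ and $\Phi$. By Ruelle's theorem, the two pressures agree and the Gibbs measure of $\Phi\circ\iota$ projects to $\mu_\Phi$. Hence the two measures have the same entropy, and $\nu_\Phi$ is the reduction of $\nu$ modulo $1$. Theorem~\ref{thm:B} with $b=0$ gives (i) and (ii), as well as (iii) for $h<\chi$.

Finally, let $h=\chi$. Up to a bounded error, $\log(p_{a_1\dots a_n}/|f'_{a_1\dots a_n}|)$ is a Birkhoff sum of a H\"older function with mean zero. If this function were a coboundary, we would have $\sum_{u\in A^n}|f_u'|\asymp1$. But the integral of this sum over $[0,1]$ is $k^n$. So the asymptotic variance is positive, and by the law of the iterated logarithm \cite{DP} the Birkhoff sums are almost surely unbounded from above. Since $\nu(f_u(I))\ge p_u$, the upper density of $\nu$ is infinite $\nu$-almost everywhere. Thus $\nu$ and $\nu_\Phi$ are singular.
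\end{proof}

\begin{remark}\label{rem:SVZ}
In \cite{SVZ} one is given H\"older potentials $\varphi_i$ with Ruelle operators $L_i$, and a driving measure $\rho$ for which the logarithms of $p_i(\omega)=\frac{d\rho}{d\rho\circ\theta}(i\omega)$ are H\"older. Assume that $\rho$ has full support, and put
\[
\Phi(\omega,x):=\varphi_{\omega_1}(x)+\ln p_{\omega_1}(\theta\omega).
\]
For a function $g$ on $\bbT$, the annealed operator $\cA_n(g)=\sum_{|w|=n}\rho([w])L_w(g)$ is obtained by applying the transfer operator of $\Phi$ to $g$ $n$ times and integrating against $\rho$. Hence the annealed measure $\pi$, which is the limit of $\cA_n(\cdot)/\cA_n(\mathbf 1)$, is the marginal of the conformal measure of $\Phi$. Therefore $\pi\asymp\nu_\Phi$.

The quenched measures satisfy $L_i^*\mu_\omega=\lambda_{i,\omega}\mu_{i\omega}$, where $\lambda_{i,\omega}$ is positive and H\"older in $\omega$ \cite[Proposition 5.1]{SVZ}. So $d\mu_\omega\,d\rho(\omega)$ is the conformal measure of $\Phi':=\Phi-\ln\lambda_{\omega_1,\theta\omega}$, and $\int\mu_\omega\,d\rho\asymp\nu_{\Phi'}$. Theorem~\ref{thm:A} thus gives the dimension of both averages and decides their absolute continuity.
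\end{remark}

\begin{thebibliography}{99}

\bibitem{Bal} V. Baladi, Correlation spectrum of quenched and annealed equilibrium states for random expanding maps, \emph{Comm. Math. Phys.} 186 (1997).

\bibitem{BKT} B. B\'ar\'any, I. Kolossv\'ary and S. Troscheit, On exponential separation of analytic self-conformal sets on the real line, preprint, 2025.

\bibitem{BSSS} B. B\'ar\'any, K. Simon, B. Solomyak and A. \'Spiewak, Typical absolute continuity for classes of dynamically defined measures, \emph{Adv. Math.} 399 (2022).

\bibitem{BZ} T. B\'enard and Z. Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

\bibitem{Bou} J. Bourgain, Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012.

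\bibitem{BG} J. Bourgain and A. Gamburd, On the spectral gap for finitely-generated subgroups of $SU(2)$, \emph{Invent. Math.} 171 (2008).

\bibitem{Bow} R. Bowen, \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{DP} M. Denker and W. Philipp, Approximation by Brownian motion for Gibbs measures and flows under a function, \emph{Ergodic Theory Dynam. Systems} 4 (1984).

\bibitem{Erd} P. Erd\H{o}s, On a family of symmetric Bernoulli convolutions, \emph{Amer. J. Math.} 61 (1939).

\bibitem{FH} D.-J. Feng and H. Hu, Dimension theory of iterated function systems, \emph{Comm. Pure Appl. Math.} 62 (2009).

\bibitem{GGW} S. Gan, S. Guo and H. Wang, A restricted projection problem for fractal sets in $\mathbb R^n$, \emph{Camb. J. Math.} 12 (2024); arXiv:2211.09508.

\bibitem{Gar} A. Garsia, Arithmetic properties of Bernoulli convolutions, \emph{Trans. Amer. Math. Soc.} 102 (1962).

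\bibitem{Hoc} M. Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).

\bibitem{Kif} Y. Kifer, Large deviations in dynamical systems and stochastic processes, \emph{Trans. Amer. Math. Soc.} 321 (1990).

\bibitem{KK} S. Kittle and C. Kogler, On absolute continuity of inhomogeneous and contracting on average self-similar measures, preprint, 2024.

\bibitem{LM} E. Lindenstrauss and A. Mohammadi, Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$, \emph{Invent. Math.} 231 (2023).

\bibitem{MSU} V. Mayer, B. Skorulski and M. Urba\'nski, \emph{Distance Expanding Random Mappings, Thermodynamical Formalism, Gibbs Measures and Fractal Geometry}, Lecture Notes in Math. 2036, Springer, 2011.

\bibitem{Mil} J. Milnor, \emph{Dynamics in One Complex Variable}, third edition, Princeton University Press, 2006.

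\bibitem{OAI} OpenAI, The entropy-rate dimension formula for self-similar measures on the line, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Rap} A. Rapaport, Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\mathbb R$, preprint, 2024.

\bibitem{RS} H. Ren and W. Shen, A dichotomy for the Weierstrass-type functions, \emph{Invent. Math.} 226 (2021).

\bibitem{SSS} S. Saglietti, P. Shmerkin and B. Solomyak, Absolute continuity of non-homogeneous self-similar measures, \emph{Adv. Math.} 335 (2018).

\bibitem{Shm} P. Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem{SSU} K. Simon, B. Solomyak and M. Urba\'nski, Invariant measures for parabolic IFS with overlaps and random continued fractions, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{Sol} B. Solomyak, On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem), \emph{Ann. of Math.} 142 (1995).

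\bibitem{SVZ} M. Stadlbauer, P. Varandas and X. Zhang, Quenched and annealed equilibrium states for random Ruelle expanding maps and applications, arXiv:2004.04763.

\bibitem{Tsu} M. Tsujii, Fat solenoidal attractors, \emph{Nonlinearity} 14 (2001).

\bibitem{Var} P. Varj\'u, Absolute continuity of Bernoulli convolutions for algebraic parameters, \emph{J. Amer. Math. Soc.} 32 (2019).

\end{thebibliography}

\end{document}
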